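\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\title{Bounds on the Leopoldt defect in $\PGL_2$ towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $p$ and a Hilbert newform of regular weight without complex multiplication. Let $K_\infty=\bigcup K_n$ be the tower of number fields cut out by its projective $p$-adic Galois representation. This tower contains no $\Z_p$-extension. We prove the weak Leopoldt conjecture for $K_\infty$. Equivalently, the Leopoldt defect of $K_n$ is smaller than the degree of $K_n$ by a fixed power. The same holds for non-CM elliptic curves over CM fields.
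\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $p$ be a prime and $K$ a number field. The $p$-adic logarithms give a linear map
\begin{equation}\label{reg}
\OO_K^\times\otimes_{\Z}\Q_p\longrightarrow \prod_{v\mid p}K_v .
\end{equation}
The dimension $\delta(K)$ of its kernel is the \emph{Leopoldt defect} of $K$. By class field theory, $K$ has exactly $r_2(K)+1+\delta(K)$ independent $\Z_p$-extensions. Leopoldt conjectured that $\delta(K)=0$. Brumer \cite{Brumer} proved this for abelian extensions of $\Q$ and of imaginary quadratic fields. For a general field, the best known estimate is Waldschmidt's \cite{Wal}:
\begin{equation}\label{wald}
\delta(K)\leq \tfrac12 \rank \OO_K^\times .
\end{equation}
Laurent \cite{Laurent} refined this for Galois extensions of $\Q$; see also Maksoud \cite{Maksoud}. Let $\tau$ be an irreducible $\bar\Q_p$-representation of $\Gal(K/\Q)$, and let $\tau^+$ be the subspace fixed by a complex conjugation. Write $\delta(\tau)$ for the multiplicity of $\tau$ in the kernel of \eqref{reg}. Then
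\begin{equation}\label{laurent}
\delta(\tau)\leq \frac{(\dim\tau^+)^2}{\dim\tau+\dim\tau^+}.
\end{equation}
Both bounds come from transcendence theory, and both allow a positive proportion of the units to lie in the kernel.

In Iwasawa theory one needs an asymptotic form of the conjecture. Let $k$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$. Let $k_S$ be the maximal extension of $k$ unramified outside $S$, and let $K_\infty\subset k_S$ be an infinite $p$-adic Lie extension of $k$. The \emph{weak Leopoldt conjecture} for $K_\infty$ asserts that
\begin{equation}\label{WL}
H^2\big(\Gal(k_S/K_\infty),\Q_p/\Z_p\big)=0 .
\end{equation}
This is the basic hypothesis in the structure theory of the $S$-ramified Iwasawa module; see Ochi and Venjakob \cite{OV} and Venjakob \cite{Ven}. It is known when $K_\infty$ contains the cyclotomic $\Z_p$-extension of $k$ \cite[\S10.3]{NSW}. In some other cases it follows from the vanishing of a $\mu$-invariant; see Kleine \cite{Kleine}. In general it is open.

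Suppose that $\Gal(K_\infty/k)$ has a semisimple Lie algebra. Then $K_\infty$ contains no $\Z_p$-extension of any number field, so the cyclotomic argument is not available. Moreover, the usual deduction of \eqref{WL} from Leopoldt's conjecture for the bottom layer breaks down. It relies on a strong form of Nakayama's lemma, which fails for such groups by Balister and Howson \cite{BH}.

The first examples of these extensions come from modular forms. Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, and let $\rho:G_k\to\GL_2(\OO)$ be a continuous representation. Let $K_\infty$ and $K_n$ be the fixed fields of the kernels of
\[
G_k\to\PGL_2(\OO)\qquad\text{and}\qquad G_k\to \PGL_2(\OO/p^n),
\]
and let $d$ be the dimension of the $p$-adic Lie group $\Gal(K_\infty/k)$. We prove the weak Leopoldt conjecture for these towers.

\begin{thm}\label{main}
Let $p$ be any prime and let $k$ be a totally real field or a CM field. Suppose that $\rho$ is one of the following:
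\begin{enumerate}
\item[(a)] the restriction to $G_k$ of a $p$-adic representation attached to a non-CM Hilbert newform over a totally real subfield of $k$, whose weights are at least $2$ and of the same parity;
\item[(b)] the $p$-adic Tate module of an elliptic curve over $k$ without complex multiplication over $\bar\Q$.
\end{enumerate}
Then \eqref{WL} holds for every $S$ such that $K_\infty\subset k_S$, and
\begin{equation}\label{mainbound}
\delta(K_n)=O\big([K_n:\Q]^{1-1/d}\big).
\end{equation}
\end{thm}

There is no assumption on the level, on the reduction at $p$, or on the residual representation. In case (b) we have $d=3$ by Serre's open image theorem, so $\delta(K_n)=O([K_n:\Q]^{2/3})$. For comparison, \eqref{wald} gives about $[K_n:\Q]/4$. Case (b) uses the recent preprint \cite{AHTW}, and case (a) does not.

For individual Artin representations the gain is larger. Let $A/\Q$ be an elliptic curve, and let $p$ be an odd prime such that $G_\Q\to\GL(T_pA)$ is surjective. Then $\Gal(K_n/\Q)=\PGL_2(\Z/p^n)$. Given a primitive Dirichlet character $\psi$ modulo $p^n$, let $\tau_\psi$ be the representation of this group induced from the character
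$\left(\begin{smallmatrix}a&*\\0&b\end{smallmatrix}\right)\mapsto\psi(a/b)$
of the upper triangular subgroup.

\begin{cor}\label{artin}
For $n\geq2$, the Artin representation $\tau_\psi$ is irreducible of dimension $p^{n-1}(p+1)$, and $\delta(\tau_\psi)$ is bounded independently of $n$ and $\psi$.
\end{cor}

Here $\dim\tau_\psi^+=\frac12\dim\tau_\psi\pm1$, so \eqref{laurent} gives only about $\frac16\dim\tau_\psi$. We do not prove that any of these defects is zero. We also do not treat groups of higher rank or arbitrary base fields, because the required vanishing of Selmer groups is not known there.

\subsection{Outline of the proof}
Let $G=\Gal(K_\infty/k)$. The defect $\delta(K_n)$ is the dimension of a Galois cohomology group $H^2$ with coefficients in a representation of $G$ with finite image. We study instead the algebraic representations
\[
W_i=\Sym^{2i}\rho\otimes(\det\rho)^{-i}.
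\]
These occur in the adjoint representations of the symmetric powers of $\rho$. The Taylor--Wiles method gives the vanishing of their Bloch--Kato Selmer groups, in case (a) after a suitable quadratic twist \cite{NT1,NT2,Thorne,AHTW}. An Euler characteristic computation then bounds $H^2$ independently of the weight $i$; see Proposition~\ref{bounded}.

Next we pass from the algebraic representations to those with finite image. One complex of modules over the Iwasawa algebra of $G$ computes the cohomology of both kinds. If \eqref{WL} fails, this complex produces a nonzero measure $x$ on $G$ whose rank as an operator on $W_i$ is at most $\dim H^2(W_i)$ for every $i$. On the other hand, the rank of any nonzero measure on $W_i$ tends to infinity with $i$; see Proposition~\ref{rank}. To prove this, we evaluate binary forms along orbits on which $G$ acts freely and apply the $p$-adic Stone--Weierstrass theorem. This contradiction gives \eqref{WL}, and Harris's counting argument \cite{Harris} turns \eqref{WL} into \eqref{mainbound}.

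Iwasawa modules were used to bound multiplicities of automorphic forms in the level aspect by Calegari and Emerton \cite{CE}, and in the weight aspect by Marshall \cite{Marshall} and Fu \cite{Fu}. The last two papers carry information from the level to the weight, and we carry it the other way. A different, conditional link between automorphic forms and Leopoldt's conjecture is due to Khare and Thorne \cite{KT}.

\subsection{Notations}
We write $E$ for the fraction field of $\OO$. We let $G\subset\PGL_2(\OO)$ be the projective image of $\rho$, and $G_n=\Gal(K_\infty/K_n)$. We realize $W_i$ as the space of binary forms of degree $2i$ over $E$, with the action
\[
(gP)(v)=\det(g)^{-i}P(vg),
\]
where $v$ is a row vector. It is a self-dual representation of $G$ of dimension $2i+1$. The Iwasawa algebra $\OO[[G]]$ is the algebra of $\OO$-valued measures on $G$, and $x\mapsto x^*$ is the anti-involution induced by $g\mapsto g^{-1}$.

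For $k\subset K\subset k_S$ we put $G_{K,S}=\Gal(k_S/K)$. Cohomology is continuous, $h^j$ is the dimension of $H^j$ over the coefficient field, and $H^1_f$ is the Bloch--Kato Selmer group. If $K$ is a number field, class field theory and the global Euler characteristic formula give
\begin{equation}\label{defectH2}
\delta(K)=h^2(G_{K,S},\Q_p).
\end{equation}
It is clear from \eqref{reg} that $\delta(K)\leq\delta(K')$ when $K\subset K'$. All implied constants are independent of $n$ and $i$.

\section{Galois cohomology of the symmetric powers}
\subsection{Adjoint Selmer groups}
We first state the four results on automorphic forms that we use. We fix an isomorphism $\bar\Q_p\cong\mathbb{C}$ and write $r_\Pi$ for the $p$-adic Galois representation attached to $\Pi$.

Let $F$ be a totally real field. Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\mathbb{A}_F)$ without CM. These are the representations given by the newforms in Theorem~\ref{main}(a). The representation $r_\pi$ is totally odd, and it is de Rham with distinct Hodge--Tate weights at every embedding. It is irreducible and not induced, and its projective image is infinite. Hence the Zariski closure of its image contains $\SL_2$.

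\begin{thm}[Barnet-Lamb, Gee, Geraghty and Taylor]\label{potential}
Every totally real finite extension of $F$ is contained in a totally real number field $F'$ such that $r_\pi|_{G_{F'}}\cong r_{\pi'}$ for a regular algebraic cuspidal representation $\pi'$ of $\GL_2(\mathbb{A}_{F'})$.
\end{thm}
\begin{proof}
Apply \cite[Theorem 5.4.1]{BLGGT} to the restriction of the compatible system of $\pi$, which is totally odd, polarized, regular and irreducible.
\end{proof}

\begin{thm}[Newton and Thorne]\label{sym}
For every $i\geq1$ there is a regular algebraic, essentially self-dual, cuspidal representation $\Pi$ of $\GL_{i+1}(\mathbb{A}_F)$ with $r_\Pi\cong\Sym^ir_\pi$.
\end{thm}
\begin{proof}
See \cite[Theorem A and Lemma 2.1]{NT2}.
\end{proof}

Let $L/F$ be a totally imaginary quadratic extension, $\eta$ its quadratic character, and $c\in G_F$ a complex conjugation. A polarization of a representation $r$ of $G_L$ provides a perfect pairing and a character $\mu$ such that
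\begin{equation}\label{pol}
\langle r(g)x,r(cgc)y\rangle=\mu(g)\langle x,y\rangle\qquad(g\in G_L).
\end{equation}
The conjugation action of $G_L$ on $\End(r)$ extends to $G_F$ by letting $c$ send an endomorphism to minus its adjoint for this pairing; see \cite[\S2.1]{CHT}. The resulting representation of $G_F$ is denoted by $\ad r$.

\begin{thm}[Thorne]\label{thorne}
Let $\Pi$ be a polarizable, regular algebraic, cuspidal representation of $\GL_m(\mathbb{A}_L)$. If $r_\Pi|_{G_{L(\zeta_{p^\infty})}}$ is irreducible, then $H^1_f(F,\ad r_\Pi)=0$.
\end{thm}
\begin{proof}
This is the main theorem of \cite{Thorne}, which strengthens \cite{NT1}.
\end{proof}

\begin{thm}[A'Campo, Hevesi, Thorne and Whitmore]\label{ahtw}
Let $\rho$ be the $p$-adic Tate module of a non-CM elliptic curve over a CM field $L$. Then $H^1_f(L,W_i)=0$ for every $i\geq1$.
\end{thm}
\begin{proof}
The representation $W_i$ is a direct summand of $\End(\Sym^i\rho)$, so this follows from the vanishing of the adjoint Selmer group of $\Sym^i\rho$ in \cite{AHTW}. As noted in the introduction to that paper, its theorem applies because $\Sym^i\rho$ is pure, is potentially automorphic by \cite{ACC}, and has enormous image.
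\end{proof}

We now isolate the part of Theorem~\ref{thorne} that we need.

\begin{prop}\label{vanish}
If $\rho=r_\pi$, then $H^1_f(F,W_i\otimes\eta^{i+1})=0$ for every $i\geq1$.
\end{prop}
\begin{proof}
Put $r=\Sym^i\rho$. The commutator subgroup of $\rho(G_L)$ is Zariski dense in $\SL_2$, so $r$ is irreducible on $G_{L(\zeta_{p^\infty})}$. In particular $r\not\cong r\otimes\eta$. By Theorem~\ref{sym} and quadratic base change \cite{AC}, the representation $r|_{G_L}$ is attached to a polarizable, regular algebraic, cuspidal representation of $\GL_{i+1}(\mathbb{A}_L)$. By Theorem~\ref{thorne}, it suffices to show that $W_i\otimes\eta^{i+1}$ is a direct summand of $\ad(r|_{G_L})$.

Let $B$ be the $\SL_2$-invariant bilinear form on $\Sym^i$, and let $X^\dagger$ be the adjoint of an endomorphism $X$ with respect to $B$. The pairing $\langle x,y\rangle=B(x,r(c)y)$ satisfies \eqref{pol} with $\mu=(\det\rho)^i$. Therefore $c$ acts on $\ad(r|_{G_L})$ by
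\[
X\longmapsto -r(c)X^\dagger r(c)^{-1}.
\]
Under conjugation by $\GL_2$ we have $\End(r)=\bigoplus_{j=0}^iW_j$. The summand $W_j$ is spanned by the conjugates of $e^j$, where $e$ is the image of a nonzero nilpotent element of $\mathfrak{sl}_2$. Since $e^\dagger=-e$, we have $X^\dagger=(-1)^jX$ on $W_j$. Hence $\ad(r|_{G_L})=\bigoplus_{j=0}^iW_j\otimes\eta^{j+1}$.
\end{proof}

\subsection{A bound independent of the weight}

\begin{prop}\label{bounded}
Let $k$ be a number field. Let $\rho:G_{k,S}\to\GL_2(\OO)$ be odd at every real place, and de Rham with distinct Hodge--Tate weights at every embedding $k\to\bar\Q_p$. Let $\chi:G_{k,S}\to\{\pm1\}$ be a character. If $H^1_f(k,W_i\otimes\chi)=0$, then
\[
h^2(G_{k,S},W_i\otimes\chi)\leq [k:\Q]+|S|.
\]
\end{prop}
\begin{proof}
Put $V=W_i\otimes\chi$. We first show that $h^2(k_v,V)\leq1$ for every finite place $v$. By local duality, $h^2(k_v,V)=h^0(k_v,V(1))$.

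Suppose that $v\mid p$. At each embedding, the Hodge--Tate weights of $V$ are $jw$ with $-i\leq j\leq i$, for some $w\neq0$. They are distinct, so $h^0(k_v,V(1))\leq 1$.

Suppose that $v\nmid p$. Let $\sigma$ be a lift of the arithmetic Frobenius, $q_v$ the size of the residue field, and $\alpha$ the ratio of the eigenvalues of $\rho(\sigma)$. The eigenvalues of $\sigma$ on $V(1)$ are $\chi(\sigma)q_v\alpha^j$ with $-i\leq j\leq i$. If $\alpha$ is a root of unity, none of them equals $1$. Otherwise they are distinct. In both cases $h^0(k_v,V(1))\leq1$.

For $v\nmid p$ we have $\dim H^1_f(k_v,V)=h^0(k_v,V)$. For $v\mid p$, \cite[Corollary 3.8.4]{BK} gives $\dim H^1_f(k_v,V)=h^0(k_v,V)+i[k_v:\Q_p]$. By the local Euler characteristic formula,
\[
\dim \frac{H^1(k_v,V)}{H^1_f(k_v,V)}=
\begin{cases}
h^2(k_v,V)&\text{if }v\nmid p,\\
h^2(k_v,V)+(i+1)[k_v:\Q_p]&\text{if }v\mid p.
\end{cases}
\]
Since $H^1_f(k,V)=0$, the group $H^1(G_{k,S},V)$ injects into the sum of these quotients over the finite places of $S$. Hence
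\[
h^1(G_{k,S},V)\leq (i+1)[k:\Q]+|S|.
\]
The global Euler characteristic formula gives
\[
h^2(G_{k,S},V)\leq h^1(G_{k,S},V)-\sum_{v\mid\infty}\big([k_v:\mathbb{R}]\dim V-h^0(k_v,V)\big).
\]
A complex place contributes $2i+1$ to the sum. At a real place, the two eigenspaces of complex conjugation have dimensions $i$ and $i+1$, so the contribution is at least $i$. Thus the sum is at least $i[k:\Q]$, and the proposition follows.
\end{proof}

\section{Modules over the Iwasawa algebra}
In this section $k$ is any number field and $\rho:G_k\to\GL_2(\OO)$ is any continuous representation such that $K_\infty\subset k_S$. We assume that $G$ is infinite and that $K_\infty$ is totally imaginary.

\subsection{The rank of a measure on $W_i$}
For open subgroups of $\SL_2(\Z_p)$, sharper results of the following kind come from the work of Ardakov and Wadsley \cite{AW} and Fu \cite{Fu}. We give a direct proof that applies to every closed subgroup of $\PGL_2(\OO)$ and every $p$.

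\begin{prop}\label{rank}
Let $x\in\OO[[G]]$ be nonzero. The rank of $x$ as an endomorphism of $W_i$ tends to infinity with $i$.
\end{prop}
\begin{proof}
Fix $m\geq1$ and an infinite set $I$ of positive integers. It is enough to find $i\in I$ for which the rank is at least $m$. After shrinking $I$, we may assume that its elements, taken in increasing order, converge to some $s\in\widehat\Z$.

Choose points $z_1,\dots,z_m\in\PP^1(\bar E)$ such that $z_j$ has degree $j+2$ over $E$. A fixed point of a nontrivial element of $\PGL_2(E)$ has degree at most $2$, and $\PGL_2(E)$ preserves degrees. So the $z_j$ have trivial stabilizers in $G$ and lie in distinct orbits. Let $E'/E$ be a finite extension over which all the $z_j$ are defined, and let $\OO'$ be its ring of integers. Then
\begin{equation}\label{embed}
\{1,\dots,m\}\times G\longrightarrow\PP^1(E'),\qquad (j,g)\longmapsto z_jg,
\end{equation}
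is a closed embedding of profinite spaces. We may compute the rank of $x$ on $W_i'=W_i\otimes_EE'$.

Let $Q$ be a binary quadratic form over $\OO'$ whose reduction is irreducible over the residue field. It takes unit values on all primitive vectors of $(\OO')^2$. Choose a primitive vector $v_j$ on the line $z_j$, and define a continuous function
\[
u_j:G\to(\OO')^\times,\qquad u_j(g)=Q(v_jg)/\det(g).
\]
The group $(\OO')^\times$ is profinite, so $u_j^s$ is defined, and $u_j^i\to u_j^s$ uniformly as $i\to\infty$ in $I$.

For a continuous function $f:\PP^1(E')\to E'$, put
\[
\lambda_j(f)=\int_G u_j(g)^s f(z_jg)\,dx(g).
\]
Since $x\neq0$, there is a continuous function $h:G\to E'$ with $\int h\,dx=1$. By \eqref{embed}, there are continuous functions $f_1,\dots,f_m$ on $\PP^1(E')$ such that $f_l(z_lg)=u_l(g)^{-s}h(g)$ and $f_l(z_jg)=0$ for $j\neq l$. For these functions, $(\lambda_j(f_l))$ is the identity matrix.

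The spaces $Q^{-i}W_i'$ consist of continuous functions on $\PP^1(E')$, and they increase with $i$. Their union $\mathcal{A}$ is an $E'$-algebra containing the constants. It separates points, since it contains $\ell^2/Q$ for every linear form $\ell$. By the $p$-adic Stone--Weierstrass theorem \cite{Kap}, $\mathcal{A}$ is dense in the space of all continuous functions. So we may replace $f_1,\dots,f_m$ by elements of $\mathcal{A}$ and still have $\det(\lambda_j(f_l))\neq0$.

For large $i$, the form $P_{l,i}=Q^if_l$ lies in $W_i'$, and
\[
(xP_{l,i})(v_j)=\int_G\det(g)^{-i}P_{l,i}(v_jg)\,dx(g)=\int_Gu_j(g)^if_l(z_jg)\,dx(g).
\]
This tends to $\lambda_j(f_l)$ as $i\to\infty$ in $I$. Hence $xP_{1,i},\dots,xP_{m,i}$ are linearly independent for all large $i\in I$.
\end{proof}

\subsection{The relation module}\label{relation}
Put $\Gamma=G_{k,S}$ and $H=G_{K_\infty,S}$, so that $G=\Gamma/H$. Fix an open normal uniform pro-$p$ subgroup $N$ of $G$, contained in $G_2$, whose fixed field $K$ is totally imaginary. The group $\Gamma_K=G_{K,S}$ has $p$-cohomological dimension at most $2$, and its cohomology with coefficients in $\F_p$ is finite \cite[\S8.3]{NSW}.

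We work with compact modules, as in \cite[\S5.2]{NSW}. Coinvariants are taken in this category, and $H_j(U,M)$ is the Pontryagin dual of $H^j(U,M^\vee)$. The projective modules are the direct summands of products of copies of the completed group ring. They remain projective after restriction to a closed subgroup, and after tensoring with a representation on a finite free $\OO$-module.

Given a character $\chi:\Gamma\to\{\pm1\}$, choose an exact sequence of compact $\OO[[\Gamma]]$-modules
\begin{equation}\label{res}
0\to R\to P_1\to P_0\to\OO(\chi)\to0
\end{equation}
with $P_0$ and $P_1$ projective. Let $U\subset\Gamma$ be a closed subgroup, and let $T$ be a representation of $\Gamma$ on a finite free $\OO$-module. Dimension shifting gives
\begin{equation}\label{H2}
H_2\big(U,T(\chi)\big)=\ker\big((R\otimes T)_U\to(P_1\otimes T)_U\big).
\end{equation}
By the bound on the cohomological dimension, $R$ is projective over $\OO[[\Gamma_K]]$. Therefore the $\OO[[G]]$-module $R_H$ is projective over $\OO[[N]]$.

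\subsection{The finite layers}
Put $\Lambda=\Z_p[[N]]$, $N_n=N^{p^n}$ and $\Lambda_n=\Z_p[N/N_n]$. The ring $\Lambda$ is a local noetherian domain, and $\Lambda_n$ has rank $p^{dn}$ over $\Z_p$; see \cite[Chapters 4 and 7]{DDMS}. The next lemma is a special case of a theorem of Harris \cite{Harris}. We include the short proof.

\begin{lem}\label{harris}
Let $y\in\Lambda$ be nonzero. The kernel and cokernel of right multiplication by $y$ on $\Lambda_n$ have $\Z_p$-rank $O(p^{(d-1)n})$.
\end{lem}
\begin{proof}
The two ranks are equal, and they do not change if we divide $y$ by a power of $p$. So we may assume that the image $\bar y\in\F_p[[N]]$ is nonzero. It is then enough to bound the dimension of $\F_p[N/N_n]/\F_p[N/N_n]\bar y$.

Let $g_1,\dots,g_d$ be topological generators of $N$. The graded ring of $\F_p[[N]]$ for the augmentation filtration is $\F_p[X_1,\dots,X_d]$, where $X_j$ is the symbol of $g_j-1$ \cite[Theorem 7.24]{DDMS}. The symbol of $g_j^{p^n}-1$ is $X_j^{p^n}$. Let $Y$ be the symbol of $\bar y$. The dimension in question is at most that of
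\[
\F_p[X_1,\dots,X_d]\big/\big(Y,X_1^{p^n},\dots,X_d^{p^n}\big).
\]
This space is spanned by the monomials that have all exponents less than $p^n$ and are not divisible by the lexicographically leading monomial of $Y$. There are at most $\deg(Y)p^{(d-1)n}$ of them.
\end{proof}

\begin{prop}\label{equiv}
The following are equivalent:
\begin{enumerate}
\item[(i)] $H^2(H,\Q_p/\Z_p)=0$;
\item[(ii)] $\delta(K_n)=O([K_n:\Q]^{1-1/d})$;
\item[(iii)] $\delta(K_n)=o([K_n:\Q])$.
\end{enumerate}
In particular, \textup{(i)} does not depend on $S$.
\end{prop}
\begin{proof}
We first compare the two filtrations of $G$. Embed $G$ in $\GL_4(\OO)$ through its action on $M_2(\OO)$. The logarithm identifies $N$ with a $\Z_p$-lattice $\mathfrak n$ of rank $d$. It identifies $N_n$ with $p^n\mathfrak n$, and for large $n$ it identifies $G_n$ with $\mathfrak n\cap p^nM_4(\OO)$. So there is an $n_0$ such that $N_{n+n_0}\subset G_n\subset N_{n-n_0}$ for large $n$. Since $\delta$ increases with the field, we may replace $K_n$ in (ii) and (iii) by the fixed field $K^{(n)}$ of $N_n$.

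Take a sequence \eqref{res} with coefficients $\Z_p$ and with $\chi=1$. It is a projective resolution of $\Z_p$ over $\Z_p[[\Gamma_K]]$. Hence
\[
R_H\to(P_1)_H\to(P_0)_H
\]
is a complex of projective $\Lambda$-modules that computes $H_*(H,\Z_p)$. Its $N_n$-coinvariants compute $H_*(G_{K^{(n)},S},\Z_p)$. Its reduction modulo the maximal ideal of $\Lambda$ computes $H_*(\Gamma_K,\F_p)$, which is finite. By the topological Nakayama lemma, the complex is homotopy equivalent to a complex of finite free modules
\[
\Lambda^{a_2}\xrightarrow{\ \partial\ }\Lambda^{a_1}\longrightarrow\Lambda^{a_0},\qquad a_j=\dim H_j(\Gamma_K,\F_p);
\]
compare \cite[Proposition 1.6.5]{FK}. Write $\partial$ as right multiplication by a matrix $M$, and let $\partial_n:\Lambda_n^{a_2}\to\Lambda_n^{a_1}$ be the induced map. Statement (i) says that $\partial$ is injective. By \eqref{defectH2},
\[
\delta(K^{(n)})=\rank_{\Z_p}\ker\partial_n .
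\]

Suppose that $\partial$ is injective. Then $M$ has a right inverse over the skew field of fractions of $\Lambda$. Clearing denominators on the right, we find a matrix $M'$ over $\Lambda$ and a nonzero $y\in\Lambda$ such that $MM'=y\cdot\mathrm{Id}$. So right multiplication by $y$ kills $\ker\partial_n$. Lemma~\ref{harris} gives $\delta(K^{(n)})=O(p^{(d-1)n})$. Thus (i) implies (ii), and clearly (ii) implies (iii).

Finally, suppose that $\ker\partial$ contains a vector with a nonzero coordinate $y$. The projection of $\ker\partial_n$ to that coordinate contains $\Lambda_ny$. By Lemma~\ref{harris}, we get $\delta(K^{(n)})\geq p^{dn}-O(p^{(d-1)n})$. Thus (iii) implies (i).
\end{proof}

\section{Proof of Theorem~\ref{main}}
We deduce Theorem~\ref{main} from the following criterion. It holds over any number field and makes no reference to automorphic forms.

\begin{thm}\label{criterion}
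Let $k$ be a number field and let $\rho:G_{k,S}\to\GL_2(\OO)$ be a continuous representation such that $K_\infty/k$ is infinite and $K_\infty$ is totally imaginary. Let $\chi:G_{k,S}\to\{\pm1\}$ be a character. Suppose that $h^2(G_{k,S},W_i\otimes\chi)$ is bounded on an infinite set of integers $i$. Then
\[
H^2\big(G_{K_\infty,S},(\Q_p/\Z_p)(\chi)\big)=0 .
\]
\end{thm}
\begin{proof}
We use the notation of \S\ref{relation}. Suppose that the conclusion fails. By Pontryagin duality and \eqref{H2}, there is a nonzero element
\[
z\in H_2\big(H,\OO(\chi)\big)=\ker\big(R_H\to(P_1)_H\big).
\]
Since $R_H$ is projective over $\OO[[N]]$, there is a continuous $\OO[[N]]$-linear map $\phi_0:R_H\to\OO[[N]]$ with $\phi_0(z)\neq0$. Define
\[
\phi:R_H\to\OO[[G]],\qquad \phi(w)=\sum_{g\in G/N}g\,\phi_0(g^{-1}w).
\]
This map is $G$-equivariant. The summands are supported on distinct cosets of $N$, so $\phi(z)\neq0$. Put $x=\phi(z)^*$. We claim that for every $i$,
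\begin{equation}\label{key}
\rank\big(x:W_i\to W_i\big)\leq h^2(\Gamma,W_i\otimes\chi).
\end{equation}

Let $T\subset W_i$ be a $G$-stable lattice. The continuous map
\[
R_H\otimes T\to T,\qquad w\otimes t\mapsto\phi(w)^*t,
\]
is invariant under the diagonal action of $G$. Since $H$ acts trivially on $T$, it induces a $G/N$-invariant map
\[
\Phi:(R\otimes T)_{\Gamma_K}=(R_H\otimes T)_N\longrightarrow T.
\]
For $t\in T$, the class of $z\otimes t$ maps to zero in $(P_1\otimes T)_{\Gamma_K}$. By \eqref{H2}, this class lies in $H_2(\Gamma_K,T(\chi))$. Its image under $\Phi$ is $xt$. So $\Phi$ induces a map
\[
H_2\big(\Gamma_K,T(\chi)\big)_{G/N}\longrightarrow T
\]
whose image contains $xT$. By duality, the $\OO$-rank of the source is
\[
\dim_E H^2\big(\Gamma_K,(W_i\otimes\chi)^*\big)^{G/N}=h^2\big(\Gamma,(W_i\otimes\chi)^*\big).
\]
As $W_i\otimes\chi$ is self-dual, this proves \eqref{key}.

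By Proposition~\ref{rank}, the left side of \eqref{key} tends to infinity with $i$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In both cases $G$ is infinite. The field $K_\infty$ is totally imaginary, because $\rho$ is odd at every real place. By Proposition~\ref{equiv}, it suffices to prove \eqref{mainbound}, or equivalently to prove \eqref{WL} for one set $S$.

We are free to replace $k$ by a finite extension $k'$. Indeed, this replaces $K_n$ by $k'K_n$ and does not change $d$. We have $\delta(K_n)\leq\delta(k'K_n)$ and $[k'K_n:K_n]\leq[k':k]$, so \eqref{mainbound} over $k'$ implies \eqref{mainbound} over $k$.

In case (b) we may therefore assume that $k$ is a CM field. Choose $S$ such that $\rho$ is unramified outside $S$. By Theorem~\ref{ahtw} and Proposition~\ref{bounded}, the numbers $h^2(G_{k,S},W_i)$ are bounded. Theorem~\ref{criterion} with $\chi=1$ gives \eqref{WL}.

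In case (a), Theorem~\ref{potential} allows us to assume that $k$ is a totally imaginary quadratic extension of a totally real field $F$, and that $\rho=r_\pi|_{G_k}$ for a regular algebraic cuspidal representation $\pi$ of $\GL_2(\mathbb{A}_F)$. The Zariski closure of the image of $r_\pi$ still contains $\SL_2$, so $\pi$ has no CM. Let $\eta$ be the character of $k/F$. Choose a set $S$ of places of $F$ outside which $r_\pi$ and $\eta$ are unramified. By Propositions~\ref{vanish} and~\ref{bounded},
\[
h^2(G_{F,S},W_i\otimes\eta^{i+1})\leq[F:\Q]+|S|\qquad\text{for all }i\geq1 .
\]
Let $H\subset G_{F,S}$ be the kernel of the projective representation attached to $r_\pi$. Its fixed field is totally imaginary. We apply Theorem~\ref{criterion} over $F$ twice: first with $\chi=1$ and odd $i$, then with $\chi=\eta$ and even $i$. This gives
\[
H^2(H,\Q_p/\Z_p)=H^2\big(H,(\Q_p/\Z_p)(\eta)\big)=0 .
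\]
We have $G_{K_\infty,S}=H\cap\ker\eta$. If this group equals $H$, we are done. Otherwise it has index $2$ in $H$, and the module induced from $\Q_p/\Z_p$ is an extension of $(\Q_p/\Z_p)(\eta)$ by $\Q_p/\Z_p$. Shapiro's lemma then gives \eqref{WL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{artin}]
Let $B\subset\PGL_2(\Z/p^n)$ be the upper triangular subgroup. It has index $p^{n-1}(p+1)$. Its double cosets are represented by the identity, the Weyl element, and the matrices $\gamma_j=\left(\begin{smallmatrix}1&0\\p^j&1\end{smallmatrix}\right)$ with $0<j<n$. For these $j$ we have
\[
\gamma_j\begin{pmatrix}1&p^{n-1-j}\\0&1\end{pmatrix}\gamma_j^{-1}\equiv\begin{pmatrix}1-p^{n-1}&p^{n-1-j}\\0&1+p^{n-1}\end{pmatrix}\pmod{p^n}.
\]
Let $\psi$ and $\psi'$ be primitive characters modulo $p^n$, viewed as characters of $B$. Then $\psi$ is trivial on the unipotent matrix on the left. On the matrix on the right, $\psi'$ takes the value $\psi'(1-2p^{n-1})\neq1$. So the double coset of $\gamma_j$ does not contribute to Mackey's formula. The identity contributes exactly when $\psi'=\psi$, and the Weyl element exactly when $\psi'=\psi^{-1}$. Since $p$ divides the order of $\psi$, we have $\psi\neq\psi^{-1}$. Hence $\tau_\psi$ is irreducible, and $\tau_\psi\cong\tau_{\psi'}$ only when $\psi'=\psi^{\pm1}$.

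The order of $\psi$ is divisible by $p^{n-1}$, so $\psi$ has at least $p^{n-2}(p-1)$ conjugates over $\Q_p$. Thus $\tau_\psi$ has at least $\frac12p^{n-2}(p-1)$ pairwise non-isomorphic conjugates. The kernel of \eqref{reg} for $K_n$ is defined over $\Q_p$, so each conjugate occurs in it with multiplicity $\delta(\tau_\psi)$. The curve $A$ is modular, so Theorem~\ref{main}(a) applies with $d=3$. Therefore
\[
\tfrac12p^{n-2}(p-1)\cdot p^{n-1}(p+1)\cdot\delta(\tau_\psi)\leq\delta(K_n)=O(p^{2n}),
\]
and $\delta(\tau_\psi)=O(1)$.
\end{proof}

\end{document}
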